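# Bandwidth versus local density: an $O(\log^2 n)$-approximation and a nearly matching gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $O(\log^2 n)$-approximation algorithm for the bandwidth of an $n$-vertex graph. The best previous ratio was $O(\log^3 n\,(\log\log n)^{1/4})$. Our layout is within a factor $O(\log^2 n)$ of the local density, the classical lower bound on bandwidth. The exponent 2 is optimal: we construct graphs of maximum degree three whose bandwidth exceeds their local density by a factor $\Omega(\log^2 n/\log\log n)$. This answers negatively a problem from Linial's 2002 ICM address. We also obtain, for every $2\le k\le n$, an $O(\log^2 k)$-approximation in time $2^{n/k}n^{O(1)}$. The previous trade-off gave ratio $O(k)$ in that time.

## 1. Introduction

A *layout* of an $n$-vertex graph $G=(V,E)$ is a bijection $\pi:V\to\{1,\dots,n\}$. Its bandwidth is $\max_{uv\in E}|\pi(u)-\pi(v)|$, and $\operatorname{bw}(G)$ is the minimum over all layouts. We assume that $G$ has an edge. Logarithms are to base 2.

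Write $d$ for graph distance. For real $r\ge0$, let $B(v,r)$ and $B(W,r)$ be the sets of vertices within distance $r$ of a vertex $v$ and of a set $W$. The *local density* of $G$ is
$$\beta=\beta(G)=\max_{v\in V,\ r\ge1}\frac{|B(v,r)|}{r}.$$
The maximum is attained at an integer $r$. Other normalizations in the literature differ by constant factors. Since $|B(v,r)|\le 2r\operatorname{bw}(G)+1$, we have $\operatorname{bw}(G)\ge\beta/3$.

### Previous results

**Polynomial-time approximation.** Feige [13] gave the first polylogarithmic approximation, using volume-respecting embeddings. Dunagan and Vempala [11] improved the ratio to $O(\log^3n\sqrt{\log\log n})$, and Lee [22] improved it to $O(\log^3n\,(\log\log n)^{1/4})$. The best known ratio for trees was $O(\log^{2.5}n)$, due to Gupta [16]. For caterpillars it is $O(\log n/\log\log n)$ [14]. Approximation within any constant factor is NP-hard [10]. See [4] for a recent account and a parameterized approximation.

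**The gap to local density.** Chvátalová [6] constructed trees with $\operatorname{bw}/\beta=\Omega(\log n)$, and bounded-degree expanders have a gap of the same order. Feige [13] proved $\operatorname{bw}=O(\beta\log^{3.5}n\sqrt{\log\log n})$. The embeddings of [20] remove the last factor. Also known are $\operatorname{bw}=O(\beta\log^3n)$ for planar graphs [25] and $\operatorname{bw}=O(\beta^{1.5}\log^2n)$ for all graphs [17]. Linial [24, Open Problem 2] asked whether $\operatorname{bw}=O(\beta\log n)$ always holds.

**Exponential-time approximation.** Fürer, Gaspers and Kasiviswanathan [15] gave a 2-approximation in time $O(1.9797^n)$. Cygan, Kowalik, Pilipczuk and Wykurz [7] (see also [8]) gave a $(4k-1)$-approximation in time $2^{n/k}n^{O(1)}$.

### New results

**Theorem 1.** *A deterministic polynomial-time algorithm finds, for every $n$-vertex graph of local density $\beta$, a layout of bandwidth*
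$$O\big(\beta\,\log n\,\log(2n/\beta)\big).$$
*In particular, it approximates bandwidth within $O(\log^2n)$.*

This ratio is new even for trees.

**Theorem 2.** *For every sufficiently large $n$ there is a connected $n$-vertex graph $G$ of maximum degree three with*
$$\operatorname{bw}(G)=\Omega\!\left(\beta(G)\,\frac{\log^2n}{\log\log n}\right).$$

Thus the largest possible ratio between bandwidth and local density is $(\log n)^{2-o(1)}$, and the answer to Linial's question is no.

**Theorem 3.** *For every $2\le k\le n$, bandwidth can be approximated within $O(\log^2k)$ in deterministic time $2^{n/k}n^{O(1)}$. The implied constants are absolute.*

So every sufficiently large ratio $\rho$ is achievable in time $2^{n/2^{\Omega(\sqrt\rho)}}n^{O(1)}$, compared with $2^{O(n/\rho)}n^{O(1)}$ in [7]. This algorithm may use as much space as time.

Theorem 1 also improves the bound $O(\sqrt n\log^2n)$ of Distel et al. [9] in the following structure theorem.

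**Corollary 4.** *Every $n$-vertex planar graph has a set of $O(\sqrt n\log^{3/2}n)$ vertices whose removal leaves a graph of bandwidth $O(\sqrt n\log^{3/2}n)$.*

All these results are unconditional. In particular, they do not use the recently announced subexponential algorithms for 3-SAT (see [21]).

### Method

For Theorem 1 we construct a map $f:V\to\mathbb Z$ that stretches each edge by $O(\log n)$ and has fibres of size $O(\beta\log n)$. The map is a sum of displacements, one for each distance scale, and each displacement shifts clusters of vertices. The bound on edges holds for every choice of the shifts. For random shifts, every fibre has small expected size.

Passing from expected to maximum fibre size by concentration would lose another logarithm. Instead we fix the shifts from coarse scales to fine scales by discrepancy rounding. The main point is that the finer scales, which are still random, make the contribution of each cluster a *smooth* function on $\mathbb Z$. Smooth functions have small $\ell_1$ norm in a suitable basis. The Beck–Fiala argument therefore fixes an entire scale while changing each expected fibre size by only $O(\beta)$.

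Several ingredients are borrowed. Lemma 5 is a form of the rounding theorems of [2, 18], and the basis in Lemma 6 is the Faber–Schauder basis. Random shifts of clusters appear in Rao's embedding [25]. Our clusters come from region growing [23]. Telescoping growth ratios is an idea from [12, 20]. Choosing centres by growth ratio and adding all scales in one coordinate follow [1]. The lower bound combines expanders with nesting across scales, in the spirit of the Cantor combs of [5].

## 2. Rounding sums of smooth functions

Random objects in this section take finitely many values. The values and their probabilities are rational and are listed explicitly.

**Lemma 5.** *Let $M>0$, and let $w_1,\dots,w_m$ be random vectors all of whose possible values have $\ell_1$ norm at most $M$. In polynomial time one can choose a possible value $w_i^*$ of each $w_i$ so that*
$$\Big\|\sum_i(w_i^*-\mathbb Ew_i)\Big\|_\infty\le2M.$$

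*Proof.* Let $w_{ij}$ be the possible values of $w_i$. We maintain variables $p_{ij}\in[0,1]$ with $\sum_jp_{ij}=1$, initially equal to the given probabilities. Call $p_{ij}$ *floating* if $0<p_{ij}<1$. Call a coordinate $c$ *heavy* if
$$\sum_{p_{ij}\text{ floating}}|w_{ij}(c)|>2M.$$
Variables that are not floating are never changed again. We keep each heavy coordinate of $\sum p_{ij}w_{ij}$ at its initial value.

Suppose $q>0$ variables are floating. Fewer than $q/2$ coordinates are heavy. At most $q/2$ indices $i$ have a floating variable, since each such index has at least two. So the conditions we maintain impose fewer than $q$ linear equations on the floating variables. Move to a vertex of the nonempty polytope that these equations define in $[0,1]^q$. At least one variable stops floating. Repeat until none is floating. Each linear program is defined by the original data and the variables already fixed to 0 or 1, so the running time is polynomial.

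Consider the first moment at which a coordinate is not heavy. It still has its initial value. Afterwards each variable floating at that moment changes by at most 1 overall, so the coordinate changes by at most $2M$. ∎

For a finitely supported function $g$ on $\mathbb Z$, put
$$\Delta_sg(x)=g(x+s)-2g(x)+g(x-s),\qquad \Delta=\Delta_1,$$
and define
$$\|g\|_{(r)}=\frac{\|g\|_1}{r}+r\,\|\Delta g\|_1 .$$

**Lemma 6.** *Let $r=2^t$ with $t\ge 1$ an integer. Let $g_1,\dots,g_m$ be random finitely supported functions on $\mathbb Z$, all of whose possible values satisfy $\|g\|_{(r)}\le M$. In polynomial time one can choose a possible value $g_i^*$ of each $g_i$ so that*
$$\Big\|\sum_i(g_i^*-\mathbb Eg_i)\Big\|_\infty\le16M.$$

*Proof.* Define a linear map $g\mapsto\Phi g$ whose coordinates are:

- $g(x)$, for each $x\in r\mathbb Z$;
- $(3/2)^j\Delta_sg(x)$, for each $1\le j\le t$ and each odd multiple $x$ of $s=r/2^j$.

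We claim that
$$\|\Phi g\|_1\le4\|g\|_{(r)}\qquad\text{and}\qquad\|g\|_\infty\le2\|\Phi g\|_\infty. \tag{1}$$
The lemma then follows from Lemma 5 applied to the vectors $\Phi g_i$, which involve only polynomially many nonzero coordinates.

For the first inequality we use the identity
$$\Delta_sg(x)=\sum_{|a|<s}(s-|a|)\,\Delta g(x+a). \tag{2}$$
As $x$ runs over the odd multiples of $s$, the intervals $(x-s,x+s)$ are disjoint. So the coordinates of the second kind have total absolute value at most
$$\sum_{j\ge1}(3/2)^j\,\frac r{2^j}\,\|\Delta g\|_1=3r\|\Delta g\|_1.$$

For the first kind, note that for every $1\le s\le r$,
$$2|g(x)|\le|g(x+s)|+|g(x-s)|+|\Delta_sg(x)|.$$
Sum this over $x\in r\mathbb Z$ and average over $s\in\{1,\dots,r\}$. Each integer lies in at most two of the intervals $(x-s,x+s)$, so (2) bounds the sum of the last terms by $2r\|\Delta g\|_1$. We obtain $\sum_{x\in r\mathbb Z}|g(x)|\le\|g\|_{(r)}$. This proves the first inequality in (1).

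If $x$ is an odd multiple of $s=r/2^j$, then
$$g(x)=\tfrac12\big(g(x-s)+g(x+s)\big)-\tfrac12\Delta_sg(x).$$
So the maximum of $|g|$ on $s\mathbb Z$ exceeds its maximum on $2s\mathbb Z$ by at most $\frac12(2/3)^j\|\Phi g\|_\infty$. The maximum on $r\mathbb Z$ is at most $\|\Phi g\|_\infty$. Summing over $j$ proves the second inequality. ∎

## 3. Mapping a graph to the integers

The next proposition yields both algorithms. It starts from a rough placement $y$ that is more accurate near a set $S$ of anchors. For Theorem 1, the set $S$ is a single vertex, $y=0$ and $K=n$.

**Proposition 7.** *Let $G$ be connected with $n$ vertices, and let $D\ge1$ and $K\ge2$ be integers. Let $\emptyset\ne S\subseteq V$ and put $\delta(v)=d(v,S)$. Let $y:V\to\mathbb Z$ satisfy $|y(u)-y(v)|\le1$ on every edge. Assume:*

- **(H1)** *$|B(v,r)|\le Dr$ for all $v\in V$ and $r\ge1$;*
- **(H2)** *$|\{v:\delta(v)\le r,\ |y(v)-x|\le r\}|\le Dr$ for all $x\in\mathbb Z$ and $r\ge1$;*
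- **(H3)** *$|B(v,r)|\le K$ whenever $0\le r<\delta(v)/2$.*

*Put $T=\max\{1,\lceil\log(n/D)\rceil\}$. In deterministic polynomial time one can find $f:V\to\mathbb Z$ with*
$$\max_{uv\in E}|f(u)-f(v)|=O(T+\log K),\qquad \max_x|f^{-1}(x)|=O(DT).$$
*Sorting the vertices by $f$ gives a layout of bandwidth $O(DT(T+\log K))$.*

The last sentence follows from the two bounds: the ends of an edge, and all vertices placed between them, lie in $O(T+\log K)$ fibres. The rest of this section constructs $f$.

### 3.1 Cores and weights

Define nested sets
$$A_0=V,\qquad A_t=\{v:\delta(v)>24\cdot2^t\}\quad(1\le t\le T),\qquad A_{T+1}=\emptyset.$$
For $t=1,\dots,T$ in turn, we partition $A_t$ into sets called *cores* and *shells*. Let $\mathcal C_t$ denote the family of cores at level $t$.

Weights record how long it has been since a vertex was in a core. Put $\mu_0\equiv1$ and
$$\mu_t(v)=\begin{cases}1&\text{if }v\text{ is in a core at level }t,\\ 4\mu_{t-1}(v)&\text{if }v\text{ is in a shell at level }t,\\ 0&\text{if }v\notin A_t.\end{cases}$$
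Writing $\mu_t(W)=\sum_{v\in W}\mu_t(v)$, we maintain the invariant
$$\mu_t(W)\le3\,|B(W,12\cdot2^t)|\qquad\text{for every }W\subseteq V. \tag{3}$$
It holds for $t=0$.

**Construction of level $t$.** Put $r=2^t$ and $\mu=\mu_{t-1}$. By induction, $\mu(W)\le3|B(W,6r)|$ for all $W$. For $z\in V$, let $m(z)$ be the least positive integer with
$$(9/8)^{m(z)}\ge\frac{4|B(z,9r)|}{|B(z,r)|}.$$

Start with $U=A_t$. While $U\neq\emptyset$, choose a *centre* $z\in U$ minimizing $m(z)$, and write $m=m(z)$. For $0\le j\le m$ put
$$R_j=2r+\frac{jr}m,\qquad F_j=|B(z,r)|+\mu\big(U\cap B(z,R_j)\big).$$
We have $F_m\le4|B(z,9r)|\le(9/8)^mF_0$. Hence some $j<m$ satisfies $F_{j+1}\le\frac98F_j$. For such a $j$, create the core and shell
$$C=U\cap B(z,R_j),\qquad Z=\big(U\cap B(z,R_{j+1})\big)\setminus C.$$
Set $m_C=m$ and delete $C\cup Z$ from $U$. By the choice of $j$,
$$\mu(Z)\le\tfrac18\big(|B(z,r)|+\mu(C)\big). \tag{4}$$

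**Verification of (3).** Distinct centres at this level are more than $2r$ apart, so their balls $B(z,r)$ are disjoint. The cores are also disjoint. If a shell meets $W$, its centre $z$ is within distance $3r$ of $W$. Both $B(z,r)$ and the corresponding core then lie in $B(W,6r)$. Summing (4) over these shells gives
$$\mu_t(W)\le|W|+\tfrac12|B(W,6r)|+\tfrac12\mu\big(B(W,6r)\big)\le\big(1+\tfrac12+\tfrac32\big)|B(W,12r)|.$$
This is (3).

### 3.2 Cutoff functions

For $C\in\mathcal C_t$ and $r=2^t$, define the integer-valued function
$$\psi_C(v)=\max\{0,\ 2r-4m_C\,d(v,C)\}.$$
It equals $2r$ on $C$ and changes by at most $4m_C$ along an edge. Its support is
$$\widehat C=\{v:d(v,C)<r/(2m_C)\}.$$

**Lemma 8.**

1. *For each $t$, the sets $\widehat C$ with $C\in\mathcal C_t$ are disjoint subsets of $A_{t-1}$.*
2. *If $C\in\mathcal C_t$, then $|\widehat C|\le3D2^t$ and $\mu_{t-1}(\widehat C)\le27D2^t$.*
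3. *Put $\lambda_t(u)=m_C$ if $u\in\widehat C$ for some $C\in\mathcal C_t$, and $\lambda_t(u)=0$ otherwise. Every vertex $u$ satisfies $\sum_{t=1}^T\lambda_t(u)\le13T+30\log K$.*

*Proof.* Write $r=2^t$.

(1) Suppose $C$ was created before $C'$ at level $t$. The rule for choosing centres gives $m_C\le m_{C'}$. In the notation used to create $C$, we have $C\subseteq B(z,R_j)$, while $C'$ avoids $B(z,R_{j+1})$. Therefore
$$d(C,C')>\frac r{m_C}\ge\frac r{2m_C}+\frac r{2m_{C'}},$$
and the supports are disjoint. A vertex $u\in\widehat C$ is within $r/2$ of $A_t$, so
$$\delta(u)>23r. \tag{5}$$
In particular $u\in A_{t-1}$.

(2) Since $j<m_C$, we have $\widehat C\subseteq B(z,3r)$. Now apply (H1), and use (3) to get $\mu_{t-1}(\widehat C)\le3|B(z,9r)|$.

(3) Let $u\in\widehat C$, and choose $w\in C$ with $d(u,w)<r/2$. The vertex $w$ was in $U$ when the centre of $C$ was chosen, so $m_C\le m(w)$. Since $(9/8)^6>2$,
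$$m_C\le13+6\log\frac{|B(w,9r)|}{|B(w,r)|}\le13+6\log\frac{|B(u,10r)|}{|B(u,r/2)|}.$$
By (5) and (H3), $|B(u,10r)|\le K$. The function $a(R)=\log\min\{K,|B(u,R)|\}$ is nondecreasing and takes values in $[0,\log K]$. We have shown that
$$\lambda_t(u)\le13+6\big(a(2^{t+4})-a(2^{t-1})\big),$$
and this also holds when $\lambda_t(u)=0$. Summed over $t$, the differences telescope to at most $5\log K$. ∎

### 3.3 The map and its stretch

Each core $C\in\mathcal C_t$ will receive a shift $\xi_C\in\{0,\dots,2^{t+1}-2\}$. Given the shifts, define
$$X_t(v)=\sum_{C\in\mathcal C_t}\min\{\xi_C,\psi_C(v)\},\qquad f(v)=y(v)+\sum_{t=1}^TX_t(v).$$
By Lemma 8(1), at most one term of $X_t(v)$ is nonzero. Hence $0\le X_t(v)<2^{t+1}$, and $X_t(v)=\xi_C$ when $v\in C\in\mathcal C_t$.

For an edge $uv$, only cores whose supports contain $u$ or $v$ contribute to $X_t(u)-X_t(v)$. Thus $|X_t(u)-X_t(v)|\le4\lambda_t(u)+4\lambda_t(v)$. By Lemma 8(3), **every** choice of shifts satisfies
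$$|f(u)-f(v)|\le1+8(13T+30\log K).$$
It remains to choose the shifts so that all fibres are small.

### 3.4 Random shifts

Let $\tau_s$ be the probability mass function of the sum of two independent uniform elements of $\{0,\dots,2^s-1\}$. In particular, $\tau_0$ is the point mass at 0. The only nonzero values of $\Delta\tau_s$ are $4^{-s}$, $-2\cdot4^{-s}$ and $4^{-s}$, at the points $-1$, $2^s-1$ and $2^{s+1}-1$. So
$$\|\tau_s\|_\infty=2^{-s},\qquad\|\Delta\tau_s\|_1=4\cdot4^{-s}.$$

For the analysis, let the shifts be independent, with law $\tau_t$ at level $t$. For each fixed $v$, the variables $X_1(v),\dots,X_T(v)$ are then independent. Let $\phi_{t,v}$ be the mass function of $X_1(v)+\dots+X_t(v)$, with $\phi_{0,v}=\tau_0$.

**Lemma 9.** *For $0\le t\le T$ and $v\in A_t$,*
$$\|\phi_{t,v}\|_\infty\le\frac{\mu_t(v)}{2^t},\qquad\|\Delta\phi_{t,v}\|_1\le\frac{4\mu_t(v)}{4^t}.$$

*Proof.* Let $s\le t$ be the last level at which $v$ was in a core, or $s=0$ if there is none. Then $\mu_t(v)=4^{t-s}$, and $\phi_{t,v}$ is the convolution of $\tau_s$ with a probability distribution. Such a convolution increases neither $\|\cdot\|_\infty$ nor $\|\Delta\cdot\|_1$. ∎

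**Lemma 10.** *For every $x\in\mathbb Z$, we have $\mathbb E|f^{-1}(x)|\le180DT+3D$.*

*Proof.* Fix $0\le t\le T$ and put $r=2^t$. We bound the contribution of the vertices $v\in A_t\setminus A_{t+1}$. By independence and Lemma 9, each satisfies $\Pr[f(v)=x]\le\mu_t(v)/r$.

If $t=T$, then (3) bounds their total contribution by $3n/2^T\le3D$.

Suppose $t<T$. Then $\delta(v)\le48r$. By Lemma 8(1), $X_s(v)=0$ for $s>t+1$, so $0\le f(v)-y(v)<8r$. The vertices that can contribute therefore lie in
$$W=\{v:\delta(v)\le48r,\ |y(v)-x|\le8r\}.$$
Both $\delta$ and $y$ change by at most 1 along an edge. Applying (H2) with radius $60r$ gives $|B(W,12r)|\le60Dr$. By (3), the contribution is at most $\mu_t(W)/r\le180D$. ∎

### 3.5 Fixing the shifts

We fix the levels in the order $T,T-1,\dots,1$. Once the levels above $t$ are fixed, put
$$y_t(v)=y(v)+\sum_{s>t}X_s(v),\qquad L_t(x)=\sum_{v\in V}\phi_{t,v}\big(x-y_t(v)\big).$$
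Thus $L_t(x)$ is the expected size of $f^{-1}(x)$ when levels $1,\dots,t$ are still random. Lemma 10 bounds $L_T$, and $L_0(x)$ is the final fibre size.

To fix level $t\ge1$, put $r=2^t$. For $C\in\mathcal C_t$, consider the function
$$g_C(x)=\sum_{v\in\widehat C}\phi_{t-1,v}\big(x-y_t(v)-\min\{\xi_C,\psi_C(v)\}\big).$$
It is a random function that depends only on $\xi_C$. Since $\widehat C\subseteq A_{t-1}$, Lemmas 8 and 9 show that for every value of $\xi_C$,
$$\|g_C\|_{(r)}\le\frac{|\widehat C|}r+r\cdot\frac{16\,\mu_{t-1}(\widehat C)}{r^2}\le3D+432D=435D.$$
Use Lemma 6 to choose the shifts at level $t$, and let $g_C^*$ be the resulting functions.

The vertices of $\widehat C$ contribute $\mathbb Eg_C$ to $L_t$ and $g_C^*$ to $L_{t-1}$. A vertex in no support at level $t$ contributes equally to both. As the supports are disjoint,
$$\|L_{t-1}-L_t\|_\infty=\Big\|\sum_{C\in\mathcal C_t}(g_C^*-\mathbb Eg_C)\Big\|_\infty\le16\cdot435D.$$
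Summing over the levels and using Lemma 10 gives $\|L_0\|_\infty=O(DT)$.

Finally, $2^T\le2n$. So each shift has $O(n)$ possible values, and each $\phi_{t,v}$ has $O(n)$ nonzero values. These values are dyadic rationals with $O(T^2)$ bits and are computed by convolution. The whole construction is deterministic and takes polynomial time. This proves Proposition 7. ∎

## 4. The algorithms

**Proof of Theorem 1.** Apply Proposition 7 to each component, with $D=\lceil\beta(G)\rceil$, $K=n$, $y=0$ and $S$ a single vertex. Conditions (H1) and (H2) follow from the definition of $\beta$, and (H3) is trivial. Since $\beta\le n$, we have $T=O(\log(2n/\beta))$ and $T+\log K=O(\log n)$. Concatenate the layouts of the components. The approximation guarantee follows from $\beta\le3\operatorname{bw}(G)$. ∎

**Proof of Corollary 4.** By [9, Lemma 14], for every real $D\ge1$ one can delete $O((n\log n)/D)$ vertices from an $n$-vertex planar graph so that the remaining graph has local density $O(D)$. Take $D=\sqrt{n/\log n}$ and apply Theorem 1. ∎

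**Proof of Theorem 3.** We give, for every integer $K\ge2$, an $O(\log^2K)$-approximation in time
$$2^{O((n/K)\log K)}\,n^{O(1)}.$$
Taking $K=\lceil ck^2\rceil$ for a large absolute constant $c$ proves the theorem.

By treating components separately, we may assume that $G$ is connected. By Theorem 1, we may assume $K<n$. The algorithm tries every $b\in\{1,\dots,n\}$ and outputs the best layout it finds. It suffices to analyse $b=\operatorname{bw}(G)$. Let $\pi$ be an optimal layout.

*Case 1: $b\le n/K$.* We find a bucket arrangement, as in [15], by dynamic programming in the manner of Saxe [26].

For $P\subseteq V$, let $\partial^-P$ be the set of vertices in $P$ with a neighbour outside $P$. Let $\partial^+P$ be the set of vertices outside $P$ with a neighbour in $P$. Let $\mathcal P$ be the family of sets for which both boundaries have size at most $b$.

Since $G$ is connected, a set $P\ne\emptyset,V$ consists exactly of the vertices reachable from $\partial^-P$ in $G-\partial^+P$. So $\mathcal P$ can be listed by trying all pairs of boundaries. The number of pairs is at most
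$$\Big(\sum_{i\le b}\binom ni\Big)^2\le(en/b)^{2b}\le(eK)^{2n/K}.$$
By graph search on $\mathcal P$, find a chain $\emptyset=P_0\subset\dots\subset P_q=V$ with
$$B(P_i,1)\subseteq P_{i+1},\qquad |P_{i+1}\setminus P_i|\le b.$$
The prefixes of $\pi$ of lengths $0,b,2b,\dots,n$ form such a chain. Given any such chain, list the sets $P_{i+1}\setminus P_i$ in order. Each edge lies in one of these sets or joins two consecutive ones, so the layout has bandwidth less than $2b$.

*Case 2: $b>n/K$.* We guess the rough positions of a small set of vertices, a device used for dense graphs in [19].

Let $R(v)$ be the least integer with $|B(v,R(v))|\ge K$. Scan the vertices in nondecreasing order of $R(v)$. Add $v$ to $S$ if $B(v,R(v))$ is disjoint from $B(s,R(s))$ for every $s$ already in $S$. Then $|S|\le n/K$, and every vertex satisfies $\delta(v)\le2R(v)$. This gives (H3).

Try all $K^{|S|}\le K^{n/K}$ functions $p:S\to\{1,\dots,K\}$. For each, put
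$$y(v)=\min_{s\in S}\big(p(s)+d(v,s)\big),\qquad D=6b.$$
The function $y$ changes by at most 1 along an edge. Test (H1) and (H2), which takes polynomial time, and apply Proposition 7 if they hold. Since $n/D<K$, the resulting layout has bandwidth $O(b\log^2K)$.

It remains to show that some guess passes the test. Condition (H1) holds because $\beta\le3b$. Consider the guess $p(s)=\lceil\pi(s)/b\rceil$. From $|\pi(v)-\pi(s)|\le b\,d(v,s)$ we get
$$\pi(v)/b\le y(v)\le\pi(v)/b+2\delta(v)+1.$$
If $\delta(v)\le r$ and $|y(v)-x|\le r$, it follows that $x-3r-1\le\pi(v)/b\le x+r$. For $r\ge1$, at most $(4r+1)b+1\le6br$ vertices satisfy this. So (H2) holds. ∎

## 5. The lower bound

We attach subdivided expanders of many different scales to a long path. Each expander forces an interval of the layout to be crossed by many edges. The path forces these intervals to overlap, although the local density stays of the same order as that of one expander.

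### 5.1 Subdivided expanders

We use the following standard fact [3]. There is a constant $\eta>0$ such that, for every sufficiently large even $N$, there is a 3-regular graph $H$ on $N$ vertices in which every set $Y$ of at most $N/2$ vertices has at least $\eta|Y|$ edges to its complement. Such a graph has diameter $O(\log N)$.

For $\ell\ge2$, let $H_\ell$ be obtained by replacing each edge of $H$ with a path of length $\ell$. It has diameter $O(\ell\log N)$. Its number of vertices is $M=N+\frac32N(\ell-1)$, so $N\ell\le M\le2N\ell$.

**Lemma 11.** *There is an absolute constant $\gamma>0$ such that the following hold.*

1. *For every integer $r\ge1$, a ball of radius $r$ in $H_\ell$ has at most $\min\{2N\ell,\ 7r2^{r/\ell}\}$ vertices.*
2. *Every set $X\subseteq V(H_\ell)$ with $M/3\le|X|\le2M/3$ has at least $\gamma N$ edges to its complement.*

*Proof.* (1) Consider paths of a fixed length at most $r$ from a fixed vertex. There are at most three choices for the first edge. After that, a choice arises only at a vertex of degree three. It is a choice between two edges, and it arises at most $r/\ell+1$ times. So there are at most $6\cdot2^{r/\ell}$ such paths, and the ball has at most $1+6r2^{r/\ell}$ vertices.

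(2) Let $c$ be the number of edges leaving $X$, and put $Y=X\cap V(H)$. Replacing $X$ by its complement if necessary, assume $|Y|\le N/2$. Each edge of $H$ leaving $Y$ becomes a path containing a cut edge, so $c\ge\eta|Y|$. Each subdividing path that meets $X$ has an end in $Y$ or contains a cut edge. Therefore
$$N\ell/3\le|X|\le(\ell+1)(3|Y|+c)\le2\ell(3/\eta+1)c.\qquad∎$$

Consider a layout $\pi$ of a graph containing a copy of $H_\ell$. An edge *crosses* a point $x\in\mathbb R\setminus\mathbb Z$ if its ends are placed on opposite sides of $x$. Let $x_1<\dots<x_M$ be the positions of the copy, and define its *zone* to be the real interval
$$[\,x_{\lceil M/3\rceil},\ x_{\lfloor2M/3\rfloor}\,].$$
For large $N$, the zone has length at least $M/3-2\ge N\ell/4$. By Lemma 11(2), every non-integer point of the zone is crossed by at least $\gamma N$ edges of the copy.

### 5.2 The construction

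Let $h$ be a sufficiently large even integer, and put
$$N=h^h,\qquad q=\log N=h\log h,\qquad \ell_i=h^{5i},\qquad s_i=h^3\ell_i.$$
Take a path $p_1,\dots,p_L$, called the *spine*, with $L=N\ell_{h+1}$. For each $i\in\{1,\dots,h\}$ and each $j\in\{1,\dots,L\}$ with $j\equiv i\pmod{s_i}$, add a new copy of $H_{\ell_i}$. Join one of its vertices of degree two to $p_j$ by an edge. We say that this copy has *type* $i$. Call the resulting graph $G_h$.

Every $s_i$ is a multiple of $h^3$, so at most one copy is attached to each spine vertex. Thus $G_h$ has maximum degree three. Since each $s_i$ with $i\le h$ divides $L$,
$$h^{6h+5}=L\le|V(G_h)|\le L+\sum_{i=1}^h\frac L{s_i}\,2N\ell_i\le h^{7h+5}. \tag{6}$$

**Lemma 12.** $\beta(G_h)=O(N/q)$.

*Proof.* Consider $B(v,r)$ for an integer $r\ge1$. All attaching edges are bridges. So the ball meets the spine in a subpath of at most $2r+1$ vertices. Its intersection with any copy lies in a ball of radius $r$ of that copy.

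If a copy meets the ball and does not contain $v$, it is attached to that subpath. Hence at most $2r/s_i+2$ copies of type $i$ meet the ball. Put $a_i=\min\{2N\ell_i,\,7r2^{r/\ell_i}\}$. Lemma 11(1) gives
$$|B(v,r)|\le3r+\sum_{i=1}^h\frac{2r}{s_i}a_i+2\sum_{i=1}^ha_i.$$

The first sum is at most $4rN/h^2\le4rN/q$.

In the second sum, the terms with $\ell_i<2r/q$ are bounded by a geometric series and total at most $8rN/q$. Each remaining term is at most $7r2^{q/2}=7r\sqrt N$. Since $h\sqrt N\le N/q$ for large $h$, the whole bound is $O(rN/q)$. ∎

**Lemma 13.** $\operatorname{bw}(G_h)=\Omega(hN)$.

*Proof.* Consider a layout of bandwidth $b$. We may assume $b\le hN$. We construct intervals
$$J_{h+1}\supseteq J_h\supseteq\dots\supseteq J_1$$
such that each $J_i$ has length at least $N\ell_i/4$ and, for $i\le h$, is the zone of a copy of type $i$.

Let $J_{h+1}$ be the smallest interval containing the positions of the spine. Its length is at least $L-1\ge N\ell_{h+1}/4$.

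Suppose $J_{i+1}$ has been constructed, and let $c$ be its midpoint. The spine has vertices on both sides of $c$, so some spine vertex $p$ is placed within $b$ of $c$. A copy of type $i$ is attached within distance $s_i$ of $p$. Every vertex of this copy has graph distance at most
$$s_i+1+O(q\ell_i)\le2s_i$$
from $p$. Its position therefore differs from $c$ by at most
$$b(2s_i+1)\le3h^4N\ell_i\le N\ell_{i+1}/8,$$
where we used $h\ge24$. So the entire copy is placed inside $J_{i+1}$. Let $J_i$ be its zone.

Now take a non-integer point $x\in J_1$. It lies in the zones of $h$ disjoint copies, so at least $\gamma hN$ edges cross it. The left end of each such edge occupies one of the $b$ positions immediately before $x$. All degrees are at most three, so $3b\ge\gamma hN$. ∎

**Proof of Theorem 2.** Given a large $n$, take the largest even $h$ with $h^{7h+5}\le n$. Then $h\log h=\Theta(\log n)$ and $\log h=\Theta(\log\log n)$.

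By (6), we can lengthen the spine of $G_h$, without attaching further copies, to obtain a graph $G$ with exactly $n$ vertices. This does not decrease the bandwidth, and the proof of Lemma 12 applies unchanged. Hence
$$\frac{\operatorname{bw}(G)}{\beta(G)}=\Omega(hq)=\Omega(h^2\log h)=\Omega\!\left(\frac{\log^2n}{\log\log n}\right).\qquad∎$$

## 6. What remains open

Theorems 1 and 2 leave a factor $\log\log n$ in the worst-case gap. Theorem 2 is not a computational hardness result. It shows that any approximation guarantee of $o(\log^2n/\log\log n)$ must use a lower bound stronger than local density. Our examples rely on expanders, and we do not know whether $\operatorname{bw}=O(\beta\log n)$ holds for trees or for planar graphs.
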